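\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\OO{\mathcal O}
\def\NN{\mathcal N}
\def\MM{\mathcal M}
\def\HH{\mathcal H}
\def\gn{\mathfrak n}
\def\gp{\mathfrak p}
\def\n{\noindent}
\DeclareMathOperator{\Pic}{Pic}

\title[Nilmanifold links and K\"ahler cusps]{\large Singularities with nilmanifold links and cusps of K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}\small
\textsc{Abstract.} A normal isolated singularity whose link has the homotopy type of a nilmanifold is shown to be a cone over an abelian variety. It follows that the cusps of a complete K\"ahler manifold of finite volume and pinched negative curvature are biholomorphic to complex hyperbolic cusps, and that its Siu--Yau compactification is projective.
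\end{quote}

\vskip.1in
\centerline{\large Singularit\'es bord\'ees par une nilvari\'et\'e et pointes k\"ahl\'eriennes}

\begin{quote}\small
\textsc{R\'esum\'e.} Toute singularit\'e normale isol\'ee dont l'entrelacs a le type d'homotopie d'une nilvari\'et\'e est un c\^one sur une vari\'et\'e ab\'elienne. On en d\'eduit la structure complexe des pointes d'une vari\'et\'e k\"ahl\'erienne compl\`ete de volume fini \`a courbure n\'egative pinc\'ee, et la projectivit\'e de sa compactification de Siu--Yau.
\end{quote}

\section{Abridged version}

Let $(X,x)$ be a normal isolated complex singularity of dimension $n\geq 2$, $L$ its link, and $\pi:Y\to X$ a resolution whose exceptional set $E$ is a divisor with simple normal crossings. We suppose that $L$ is aspherical with nilpotent fundamental group, and we prove that $(X,x)$ is obtained by contracting the zero section of a negative line bundle on an abelian variety $A$. The hypothesis is purely topological.

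The proof has two parts.
\begin{enumerate}
\item Local purity forces $\pi_1(L)$ to be a Heisenberg lattice. This gives a map $E\to A$ and an Euler class on $A$, whose sign is found from the intersection form of the components of $E$.
\item Almost all rank one local systems coming from $A$ have no cohomology on a given finite cover of $L$. By the Fourier--Mukai transform we deduce that
$$R^k\pi_*\OO_Y(-E)=0\quad\text{for } k>0 .$$
The map to $A$ then extends to $Y$, and lifts to an isomorphism of $(X,x)$ with the cone.
\end{enumerate}

The result applies to the points at infinity of a complete K\"ahler manifold of finite volume whose sectional curvature lies between two negative constants. \emph{Each end of such a manifold is biholomorphic to a cusp of a quotient of the ball.}

\section{Introduction}

Let $(X,x)$ be a germ of normal complex analytic space of dimension $n\ge2$, smooth outside $x$. Its link $L$ is a compact connected manifold of dimension $2n-1$. Let $A$ be an abelian variety of dimension $n-1$ and $\NN$ a line bundle on $A$ with ample dual. The normal variety
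$$C(A,\NN):=\operatorname{Spec}\bigoplus_{m\ge0}H^0(A,\NN^{-m})$$
is the total space of $\NN$ with the zero section contracted to a point $o$. We write $\NN^\times=C(A,\NN)-\{o\}$. The link of $o$ is a compact quotient of the Heisenberg group of dimension $2n-1$.

The problem of recognizing a singularity from its link goes back to Mumford \cite{Mum}: a normal surface is smooth at a point with simply connected link. Surfaces with solvable local fundamental group were studied by Wagreich \cite{Wa}, and the case $n=2$ of Theorem \ref{main} below is contained in this classical theory (see also \cite{Ne}). For $n\geq3$ Mumford's theorem fails, by Brieskorn's examples \cite{Br}. What was known about nilmanifolds concerns their topology. A torus is not a link \cite{Su,DH}. A Sasakian nilmanifold is a Heisenberg nilmanifold \cite{CDMY}; this applies to quasi-homogeneous singularities, and is the analogue of the theorem of Benson and Gordon on K\"ahler nilmanifolds \cite{BG}. We first remove the quasi-homogeneity.

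\begin{prop}\label{heis}
If $L$ is aspherical and $\pi_1(L)$ is nilpotent, then $\pi_1(L)$ is a lattice in the Heisenberg group of dimension $2n-1$, and $H^1(L,\Q)$ is pure of weight $1$.
\end{prop}

The main statement determines the analytic type.

\begin{theorem}\label{main}
Let $(X,x)$ be a normal isolated singularity of dimension $n\geq2$ with aspherical link $L$.
\begin{enumerate}
\item If $\pi_1(L)$ is nilpotent, $(X,x)$ is isomorphic to $(C(A,\NN),o)$ for some pair $(A,\NN)$.
\item If $\pi_1(L)$ is virtually nilpotent, $(X,x)$ is isomorphic to the quotient of such a germ by a finite group of automorphisms of $(A,\NN)$ acting freely on $\NN^\times$.
\end{enumerate}
\end{theorem}

Such links arise in the following problem. Let $M$ be a complete K\"ahler manifold of dimension $n\ge2$ and finite volume, with sectional curvature between two negative constants. Siu and Yau \cite{SY} proved that $M$ is the complement of a finite set in a compact normal Moishezon space $M^*$. This leaves two questions: what are the singularities of $M^*$, and is $M^*$ projective? Mok \cite{Mok} answered both for quotients of the ball, using the explicit form of the parabolic subgroups. For variable curvature and $n\geq 3$ we know of no earlier answer, even for the topology of the ends. Riemannian geometry alone gives little restriction: by Ontaneda \cite{On}, every infranilmanifold which bounds is the cusp section of a Riemannian manifold of finite volume and pinched negative curvature.

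\begin{theorem}\label{cusp}
Let $M$ and $M^*$ be as above.
\begin{enumerate}
\item At each point of $M^*-M$, the germ of $M^*$ is as in Theorem \ref{main}\,(2). Each end of $M$ has a neighbourhood biholomorphic to the quotient of a horoball of the complex hyperbolic space by a discrete group of holomorphic isometries.
\item The space $M^*$ has log canonical singularities and its canonical divisor is ample. In particular $M^*$ is projective.
\end{enumerate}
\end{theorem}

The proofs rest on the following arguments.

1) Local purity bounds the weights of $H^k(L)$ for $k<n$. Durfee and Hain \cite{DH} applied this bound to cup products. We apply it to the whole minimal model.

2) The Euler class of the Heisenberg lattice is a priori only non-degenerate. Its sign comes from the negativity argument of \cite{Mum}, with forms pulled back from $A$ in place of hyperplane sections.

3) A complex on $A$ whose twists by $\Pic^0(A)$ are almost all acyclic has homogeneous cohomology sheaves \cite{Muk}. This use of Mukai's theorem is familiar from generic vanishing theory \cite{Ha}. We apply it to the exceptional divisor of a suitable cover of $Y$.

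\section{Proof of the rigidity}

We represent the germ by its intersection $X$ with a small open ball. Thus $X$ is Stein and contractible, and $U:=X-\{x\}$ is homeomorphic to $L\times(0,1)$. We choose a resolution $\pi:Y\to X$ by blowing up centres over $x$, such that the reduced fibre $E=\bigcup E_i$ has simple normal crossings. There is then a divisor $B=\sum b_iE_i$, with all $b_i>0$, such that $-B$ is $\pi$-ample. The inclusion $E\subset Y$ is a homotopy equivalence.

A finite connected covering of $U$ extends to a finite map $X'\to X$, where $X'$ is again a normal isolated singularity (Grauert--Remmert). Isolated singularities are algebraic \cite{Ar}, and we use three results of Hodge theory.

\smallskip
\n (H1) The space $H^k(L,\Q)$ has a mixed Hodge structure (MHS) with weights $\ge0$. The restriction $H^k(E,\Q)=H^k(Y,\Q)\to H^k(L,\Q)$ is a morphism of MHS, and $H^{2n-1}(L,\Q)$ has weight $2n$ \cite{St}.

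\smallskip
\n (H2) \emph{Local purity.} For $k<n$ this restriction is surjective, so that $H^k(L,\Q)$ has weights $\le k$ \cite{BBD,GM,St}. See \cite{EL} for the relation of this statement with the decomposition theorem on complex varieties.

\smallskip
\n (H3) The complex minimal model of $L$ has a grading by weights, compatible with the product and the differential, which splits the weight filtration on cohomology. This is Morgan's theorem (\cite{Mor}, \S6) for the multiplicative mixed Hodge complex of the link constructed in \cite{DH,Na}.

\subsection{The weights on the fundamental group}

\begin{lemma}\label{lie}
Let $\gn=\bigoplus_{w\ge0}\gn_w$ be a graded nilpotent complex Lie algebra of dimension $2n-1$, with $n\geq 2$, and give $\gn_w^*$ the weight $w$. Suppose that $\bigwedge^{2n-1}\gn^*$ has weight $2n$, and that $H^k(\gn)$ has weights $\le k$ for $k<n$. Then $\gn=\gn_1\oplus\gn_2$ is a Heisenberg algebra with centre $\gn_2$.
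\end{lemma}

\begin{proof}
Consider the ideal $\gp=\bigoplus_{w>0}\gn_w$. We claim that $H^k(\gp)$ is pure of weight $k$ for $k<n$. Its weights are clearly $\geq k$. Suppose that $H^k(\gp)_w\ne0$ with $k<n$ and $k<w$, and take $k$ minimal for this $w$. In weight $w$ the Hochschild--Serre spectral sequence has terms $H^i(\gn_0,H^j(\gp)_w)$, which vanish for $j<k$. Hence
$$H^k(\gn)_w=\big(H^k(\gp)_w\big)^{\gn_0}.$$
This space is non-zero by Engel's theorem, since $\gn_0$ acts nilpotently. That contradicts the hypothesis, and proves the claim.

Suppose that $\gn_0\neq0$, so that $d:=\dim\gp\le2n-2$. Put $k=\lfloor d/2\rfloor$; both $k$ and $d-k$ are less than $n$. A nilpotent Lie algebra has non-zero cohomology in each degree from $0$ to its dimension \cite{Di}. By Poincar\'e duality the product
$$H^k(\gp)\otimes H^{d-k}(\gp)\to H^d(\gp)$$
is therefore non-zero. Its source has weight $d$ and its target has weight $2n$, which is impossible.

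Thus $\gn_0=0$ and $\sum_w(w-1)\dim\gn_w=2n-(2n-1)=1$. It follows that $\gn=\gn_1\oplus\gn_2$ with $\dim\gn_2=1$. Let $z$ span $\gn_2^*$, and write $dz=\sum_{i=1}^r x_i\wedge y_i$ with $x_i,y_i\in\gn_1^*$ independent. The form $z\wedge x_1\wedge\dots\wedge x_r$ is closed. It is not exact, since exact forms lie in $\bigwedge\gn_1^*$. It has degree $r+1$ and weight $r+2$, so $r+1\ge n$. Hence $dz$ is non-degenerate on $\gn_1$.
\end{proof}

\n\emph{Proof of Proposition \ref{heis}.} The group $\pi_1(L)$ is finitely generated, torsion free and nilpotent. By Malcev's theorem it is a lattice in a simply connected nilpotent Lie group, which has dimension $2n-1$. Let $\gn$ be the complexified Lie algebra. By \cite{No}, $\bigwedge\gn^*$ is the minimal model of $L$, so (H3) gives a grading of $\gn$. The weights are $\ge0$, because this holds for $\gn/[\gn,\gn]$, which is dual to $H^1(L,\C)$. By (H1) and (H2), Lemma \ref{lie} applies, and $H^1(L,\C)=\gn_1^*$. \qed

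\subsection{Proof of Theorem \ref{main}}

Until \ref{finite} we suppose that $\Gamma:=\pi_1(U)$ is nilpotent. By Proposition \ref{heis} there is a central extension
\begin{equation}\label{ext}
0\to\Z\to\Gamma\to\Lambda\to0,\qquad \Lambda=H_1(U,\Z)/\text{torsion}\simeq\Z^{2n-2}.
\end{equation}
Its class $e\in H^2(\Lambda,\Z)$ is a non-degenerate alternating form, defined up to sign. It vanishes in $H^2(\Gamma,\Z)=H^2(U,\Z)$, and it spans the kernel of $H^2(\Lambda,\Q)\to H^2(U,\Q)$.

\subsubsection{The abelian variety}\label{alb}
The map $\pi_1(U)\to\pi_1(Y)$ is onto. Together with (H2), this shows that $H^1(E,\Q)\simeq H^1(L,\Q)$ and that $\Lambda=H_1(E,\Z)/\text{torsion}$. So $H^1(E,\Q)$ is pure of weight $1$. It therefore embeds in $\bigoplus H^1(E_i,\Q)$ and is polarizable. Let
$$F^1=\ker\big(H^1(E,\C)\to H^1(E,\OO_E)\big)$$
be its Hodge filtration. Then $A:=(F^1)^*/\Lambda$ is an abelian variety of dimension $n-1$.

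A class in $H^1(E,\C)$ which vanishes in $H^1(E,\OO_E)$ is the system of periods of a holomorphic function on the universal cover of $E$. A basis of $F^1$ thus gives a holomorphic map
$$a:E\to A$$
inducing the projection $\pi_1(E)\to\Lambda$. We extend it to a \emph{continuous} map $a:Y\to A$. The line $\Q e$ is the kernel of the morphism of MHS $H^2(A,\Q)\to H^2(L,\Q)$. Hence $e$ has type $(1,1)$, and $e=c_1(\NN)$ for a holomorphic line bundle $\NN$ on $A$.

\begin{lemma}\label{lift}
Every continuous map $\varphi:U\to\NN^\times$ whose composite with the projection to $A$ induces $\Gamma\to\Lambda$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
The group $\pi_1(\NN^\times)$ is a central extension of $\Lambda$ by $\Z$ of class $\pm e$. The map $\varphi_*$ is a morphism from \eqref{ext} to this extension. It is the identity on $\Lambda$, and multiplication by an integer $k$ on $\Z$. Then $ke=\pm e$, so $k=\pm1$ and $\varphi_*$ is bijective. Both spaces are aspherical.
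\end{proof}

Since $a^*e$ vanishes on $U$, the bundle $a^*\NN$ has a continuous section without zeros on $U$. After multiplication by a positive function, this section extends by zero along $E$. We obtain a map of pairs $\varphi:(Y,U)\to(\NN,\NN^\times)$. The inverse image of the Thom class $\tau$ lies in $H^2(Y,U;\Z)=\bigoplus\Z[E_i]$. It defines a divisor
\begin{equation}\label{D}
D=\sum m_iE_i\quad\text{with}\quad c_1(\OO_Y(D))=a^*e\ \text{ in } H^2(Y,\Z).
\end{equation}

The spaces $Y$ and $\NN$ have no cohomology in degree greater than $2n-2$. By Lemma \ref{lift}, $\varphi^*:H^{2n}(\NN,\NN^\times;\Z)\to H^{2n}(Y,U;\Z)=\Z$ is therefore bijective. Its source is generated by the product of $\tau$ with the class of a point of $A$. If $d_i\geq 0$ is the degree of $E_i\to A$, we find $\sum m_id_i=\pm1$. Changing the sign of $e$ if necessary, we may suppose that
\begin{equation}\label{deg}
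\sum m_id_i=1 .
\end{equation}

\subsubsection{The crucial point: the sign of the Euler class}

\begin{lemma}\label{sign}
The class $-e$ is ample, and all the $m_i$ are positive.
\end{lemma}

\begin{proof}
Let $\xi_1,\dots,\xi_{n-2}$ be independent holomorphic $1$-forms on $A$. Put $h=\bigwedge_j\sqrt{-1}\,\xi_j\wedge\bar\xi_j$, with $h=1$ if $n=2$, and
$$q_{ij}=\int_{E_i}c_1(\OO_Y(E_j))\wedge a^*h .$$
For $i\ne j$ we have $q_{ij}=q_{ji}=\int_{E_i\cap E_j}a^*h\ge0$. Since $-B$ is ample on $E_i$, we also have $\sum_jq_{ij}b_j\le0$. Hence
$$\sum_{i,j}q_{ij}m_im_j=\sum_i\Big(\sum_jq_{ij}b_j\Big)\frac{m_i^2}{b_i}
-\sum_{i<j}q_{ij}b_ib_j\Big(\frac{m_i}{b_i}-\frac{m_j}{b_j}\Big)^2\le0 .$$
By \eqref{D} and \eqref{deg} the left side equals $\sum_im_i\int_{E_i}a^*(e\wedge h)=\int_Ae\wedge h$.

Represent $e$ by a translation invariant $(1,1)$-form. The last integral is a positive multiple of the value of $e$ on the complex line $\bigcap_j\ker\xi_j$, and this line is arbitrary. So $e$ is semi-negative. It is non-degenerate, so it is negative definite.

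It follows from \eqref{D} that $-D$ is $\pi$-nef, and $D\neq0$ by \eqref{deg}. By the negativity lemma (\cite{KM}, 3.39), $D$ is effective with support $E$.
\end{proof}

\subsubsection{From the link to coherent cohomology}
To make $a$ holomorphic on $Y$, we need the following vanishing.

\begin{lemma}[Main lemma]\label{van}
We have $R^k\pi_*\OO_Y(-E)=0$ for $k>0$.
\end{lemma}

We begin with a general statement. We identify a character with the local system that it defines. A variety $Z$ is Du Bois if $\OO_Z\simeq R\epsilon_*\OO_{Z_\bullet}$ for a hyperresolution $\epsilon:Z_\bullet\to Z$. Normal crossing divisors and their quotients by finite groups are Du Bois \cite{DB,Ko}.

\begin{lemma}\label{coh}
Let $X'\to X$ be the finite map defined by a finite connected covering $U'\to U$, and let $Y'\to X'$ be a projective modification which is an isomorphism over $U'$. Suppose that $Y'$ has rational singularities and that the reduced fibre $E'=Y'-U'$ is Du Bois. Let $\chi$ be a unitary character of $\pi_1(Y')$. If $H^*(U',\chi)=0$, then $H^*(E',\OO_{E'}\otimes\chi)=0$.
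\end{lemma}

\begin{proof}
We may suppose that $k<n$, since $\dim E'<n$. By the conical structure of $U'$ we have $H^k(Y',\chi)=H^k(E',\chi)$. We show that the composite
\begin{equation}\label{comp}
H^k(Y',\chi)\to H^k(Y',\OO_{Y'}\otimes\chi)\to H^k(E',\OO_{E'}\otimes\chi)
\end{equation}
is both surjective and zero.

Compute its source and its target on a smooth projective hyperresolution of $E'$, by the de Rham and Dolbeault complexes. The map is then the projection onto forms of type $(0,\bullet)$. The antiholomorphic forms with values in $\chi$ are closed and stable under pull-back, so they form a subcomplex of the de Rham complex. By Hodge theory this subcomplex projects quasi-isomorphically to the Dolbeault complex. Hence \eqref{comp} is surjective.

Let $Y''\to Y'$ be a projective resolution. The bundle $\OO_{Y''}\otimes\chi^{-1}$ is numerically trivial and $X'$ is Stein. The theorem of Grauert and Riemenschneider, in the relative form of Kawamata and Viehweg \cite{GR,Nak}, gives $H^j(Y'',K_{Y''}\otimes\chi^{-1})=0$ for $j>0$. By rationality of the singularities and Serre duality,
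$$H^k_c(Y',\OO_{Y'}\otimes\chi)=H^k_c(Y'',\OO_{Y''}\otimes\chi)=0 .$$
Since $H^k(U',\chi)=0$, every class in $H^k(Y',\chi)$ comes from a class with support in the compact set $E'$. Hence \eqref{comp} is zero.
\end{proof}

\n\emph{Proof of the main lemma.} The idea is to pass to a cover on which $D$ becomes a multiple of the reduced fibre.

\medskip
\n 1) \emph{An \'etale cover.} Let $r>0$ be a common multiple of the $m_i$. Let $p:Y_1\to Y$ be the connected \'etale cover with group $\Lambda/r\Lambda$. Put $Z=p^{-1}(E)$ and $D_1=p^*D$. We have $a\circ p=[r]\circ a_1$, where $a_1:Y_1\to A$ is continuous, holomorphic on $Z$, and onto on fundamental groups. By \eqref{D},
$$c_1(\OO_{Y_1}(D_1))=r^2a_1^*e .$$
Thus $a_1^*e$ vanishes in the vector space $H^2(Y_1,\OO_{Y_1})$. The group of line bundles with trivial Chern class is divisible. So the exponential sequence gives a line bundle $\MM$ on $Y_1$ with
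$$\MM^{r}\simeq\OO_{Y_1}(D_1),\qquad c_1(\MM)=r\,a_1^*e .$$

The space $H^1(Z,\C)$ embeds in $H^1(p^{-1}(U),\C)$. The latter has dimension $2n-2$, since $\pi_1(p^{-1}(U))$ is a Heisenberg lattice. So $a_1^*$ is bijective on $H^1(\,\cdot\,,\C)$. As $H^1(Z,\C)\to H^1(Z,\OO_Z)$ is onto, so is $H^1(A,\OO_A)\to H^1(Z,\OO_Z)$. Hence every line bundle on $Z$ with trivial Chern class comes from $\Pic^0(A)$, and
\begin{equation}\label{H}
\MM^{-1}|_Z\simeq a_1^*\HH,\qquad c_1(\HH)=-re .
\end{equation}
The line bundle $\HH$ is ample by Lemma \ref{sign}.

\medskip
\n 2) \emph{A ramified cover.} Let $s$ be the section of $\MM^r$ with divisor $D_1$. Let $q:Y'\to Y_1$ be a connected component of the normalization of $\{v\in\MM: v^r=s\}$, as in \cite{EV}, \S3. Let $E'$ be the reduced inverse image of $Z$, and put $U'=Y'-E'$. Then $U'\to U$ is a finite connected covering.

Locally, $Y'$ is a normal cover of a polydisc branched along coordinate hyperplanes. So the pair $(Y',E')$ is locally a finite quotient of a polydisc with a normal crossing divisor. Thus $Y'$ has rational singularities and $E'$ is Du Bois.

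Near a general point of a component of $Z$, the equation of the cover is $v^r=z^{m_i}$. Since $m_i$ divides $r$, the function $v$ vanishes to order one on each branch of the normalization. Hence the divisor of the section $v$ of $q^*\MM$ is exactly $E'$. Put $a'=a_1\circ q$. By \eqref{H},
\begin{equation}\label{gr}
\OO_{Y'}(-mE')/\OO_{Y'}(-(m+1)E')\simeq (a'|_{E'})^*\HH^{m}\qquad(m\ge0).
\end{equation}

\medskip
\n 3) \emph{The direct image of $\OO_{E'}$.} The homomorphism $a'_*:\pi_1(U')\to\pi_1(A)$ has central kernel, and its image $\Lambda'$ has finite index. Let $\chi$ be a unitary character of $\pi_1(A)$ which is non-trivial on $\Lambda'$. Then $H^*(\Lambda',\chi)=0$. Since $U'$ is aspherical, the Hochschild--Serre spectral sequence gives $H^*(U',\chi)=0$.

Each $P\in\Pic^0(A)$ has the form $\OO_A\otimes\chi$ with $\chi$ unitary. So Lemma \ref{coh} shows that
$$H^*(A,Ra'_*\OO_{E'}\otimes P)=0\quad\text{for all but finitely many }P\in\Pic^0(A).$$
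By base change, the Fourier--Mukai transform of $Ra'_*\OO_{E'}$ has finite support. This transform is an equivalence of derived categories. Up to a fixed shift, its inverse takes sheaves of finite length to successive extensions of elements of $\Pic^0(A)$ (\cite{Muk}, 2.2 and 3.2). Therefore each $R^ka'_*\OO_{E'}$ is such an extension, and in particular is locally free.

Since $\dim E'=\dim A$, the general fibre of $E'\to A$ is finite. For $k>0$ the locally free sheaf $R^ka'_*\OO_{E'}$ is thus generically zero, hence zero. Ample line bundles on $A$ have no higher cohomology, so
\begin{equation}\label{zero}
H^k(E',a'^*\HH^m)=H^k(A,a'_*\OO_{E'}\otimes\HH^m)=0\qquad(k>0,\ m>0).
\end{equation}

\medskip
\n 4) \emph{Descent.} Put $f=p\circ q$. By \eqref{gr} and \eqref{zero}, the sheaves $\OO_{Y'}(-E')/\OO_{Y'}(-mE')$ have no higher cohomology. The theorem on formal functions gives $R^k(\pi f)_*\OO_{Y'}(-E')=0$ for $k>0$.

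The map $f$ is finite, and the trace of a function which vanishes on $E'$ vanishes on $E$. So $\OO_Y(-E)$ is a direct summand of $f_*\OO_{Y'}(-E')$, and the lemma follows. \qed

\subsubsection{The isomorphism with the cone}\label{iso}
Since $X$ is Stein, Lemma \ref{van} shows that $H^1(Y,\OO_Y)\to H^1(E,\OO_E)$ is injective. So the classes in $F^1$ vanish in $H^1(Y,\OO_Y)$, and are represented by closed holomorphic $1$-forms on $Y$. Choose a space $W$ of such forms which maps isomorphically onto $F^1$. Integration of $W$ gives a \emph{holomorphic} map $a:Y\to A$, homotopic to the map of \ref{alb}.

The composite $H^1(A,\OO_A)\to H^1(Y,\OO_Y)\to H^1(E,\OO_E)$ is bijective, so the first map is bijective. By \eqref{D}, we may twist $\NN$ by an element of $\Pic^0(A)$ so that $a^*\NN\simeq\OO_Y(D)$.

The canonical section of $\OO_Y(D)$ now defines a holomorphic map $Y\to\NN$. By Lemma \ref{sign}, $\NN$ has ample dual and the inverse image of the zero section is $E$. Since $X$ is normal, we obtain a holomorphic map
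$$\varphi:X\to C:=C(A,\NN),\qquad\varphi^{-1}(o)=\{x\}.$$
The germ of $\varphi$ is finite. Its degree is that of the induced map
$$H_{2n}(X,U)=H_{2n-1}(U)\to H_{2n-1}(\NN^\times)=H_{2n}(C,\NN^\times),$$
which is an isomorphism by Lemma \ref{lift}. A finite map of degree one between normal germs is an isomorphism. This proves (1).

\subsubsection{Finite quotients}\label{finite}
Suppose that $\pi_1(L)$ is virtually nilpotent. A normal nilpotent subgroup of finite index gives $X=\tilde X/G$, where $\tilde X$ satisfies the hypothesis of (1) and the finite group $G$ acts freely outside the singular point.

Apply the preceding construction to $\tilde X$, with a $G$-equivariant resolution. By averaging we may take the space $W$ of \ref{iso} to be $G$-stable. Then $a$ is equivariant for an action of $G$ on $A$. Hence $G$ acts on a punctured neighbourhood of the zero section of $\NN$, and permutes the fibres. Since $G$ fixes $o$, Riemann's extension theorem extends this action across the zero section.

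For $g\in G$, let $g_0$ be the automorphism of the line bundle $\NN$ given by the derivative of $g$ along the fibres at the zero section. Each $g_0^{-1}\circ g$ preserves the fibres, so we can form the fibrewise average
$$\psi=\frac1{|G|}\sum_{g\in G}g_0^{-1}\circ g .$$
Its derivative along the fibres at the zero section is the identity, so $\psi$ is biholomorphic near the zero section. Moreover $\psi\circ g=g_0\circ\psi$ for all $g$. The linear action is free on $\NN^\times$ near the zero section, hence everywhere by homogeneity. This proves (2). \qed

\subsection{Proof of Theorem \ref{cusp}}

\subsubsection{The ends}
By the theorems of Margulis and Eberlein (\cite{Eb}; \cite{BGS}, \S10), each end of $M$ has a basis of neighbourhoods which are quotients of concentric horoballs by a group $\Gamma$. This group is virtually nilpotent, and acts freely and cocompactly on the horospheres.

Since $M^*$ is normal, the ends correspond to the points of $M^*-M$. The punctured conical neighbourhoods of such a point form a second basis of neighbourhoods of the end. In each basis the inclusions are homotopy equivalences. So the link of the point is aspherical with fundamental group $\Gamma$, and by Theorem \ref{main} the germ of $M^*$ is that of $C(A,\NN)/G$.

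Choose a hermitian metric on $\NN$ with translation invariant curvature. It is unique up to a constant factor, so it is $G$-invariant. In suitable coordinates $(z,w)$ on the universal cover $\C^{n-1}\times\C$ of $\NN^\times$, the norm of $v\in\NN^\times$ is given by
$$-\log\|v\|^2=\operatorname{Im}w-|z|^2 .$$
Thus $\{0<\|v\|<1\}/G$ is a quotient of the Siegel domain $\operatorname{Im}w>|z|^2$, which is the complex hyperbolic space. The subset $\{0<\|v\|<\varepsilon\}/G$ is the quotient of a horoball. This proves (1).

\subsubsection{The canonical divisor}
Let $u$ be a local linear coordinate on the fibres of $\NN$. The form
$$\sigma=dz_1\wedge\dots\wedge dz_{n-1}\wedge\frac{du}{u}$$
is globally defined and has no zero on $\NN^\times$. It has a simple pole along the zero section, so $C(A,\NN)$ is log canonical. The group $G$ multiplies $\sigma$ by roots of unity, so $\sigma^{|G|}$ descends to the quotient. Hence a multiple $mK_{M^*}$ is Cartier, with local generators $\sigma^m$, and $M^*$ is log canonical (\cite{KM}, 5.20).

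The K\"ahler form $\omega$ induces a metric on $K_M$, whose curvature $-\operatorname{Ric}(\omega)$ is positive. Near a point $x$ of $M^*-M$ its local weight is the strictly plurisubharmonic function
$$\phi=\log\frac{\omega^n}{|\sigma\wedge\bar\sigma|} .$$
The holomorphic sectional curvature of $\omega$ is bounded above by a negative constant. By the Ahlfors--Schwarz lemma, on a chart $\Delta^{n-1}\times\Delta^*$ of $\NN^\times$ the form $\omega$ is at most a constant times the product of the Poincar\'e metrics. On a smaller chart this gives $e^\phi=O\big((\log|u|)^{-2}\big)$. Hence $\phi$ tends to $-\infty$ at $x$.

Let $\zeta$ be a local embedding of $(M^*,x)$ in an affine space. Replace $\phi$ by a regularized maximum of $\phi$ and $|\zeta|^2-c$, with $c$ large. The new weight equals $|\zeta|^2-c$ near $x$, and equals $\phi$ outside a small neighbourhood of $x$. It is smooth and strictly plurisubharmonic. So $mK_{M^*}$ has a smooth metric of positive curvature on the compact complex space $M^*$. It is ample by Grauert's embedding theorem (\cite{Gr}, \S3). \qed

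\begin{remark}
Theorem \ref{cusp} concerns the complex structure of the ends. We do not claim that the given metric is asymptotic to the complex hyperbolic one.
\end{remark}

\end{document}
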